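\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Embedding Buildings in Euclidean Buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finitely generated Coxeter group embeds isometrically in a finite product of trees. We prove a counterpart of this theorem for buildings of every Coxeter type. A building of finite rank with a cocompact automorphism group embeds quasi-isometrically in a finite product of trees and of its own irreducible affine residues, and hence in a Euclidean building. It follows that every Kac--Moody group over a finite field embeds quasi-isometrically in a Euclidean building. If there is no irreducible affine residue of rank at least $3$, then no automorphisms are needed, the trees suffice, and the error is additive.
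\end{abstract}

\maketitle

\section*{Introduction}

A \emph{building} of type $(W,S)$ is a space assembled from copies of the Coxeter complex of $W$. We always take $S$ to be finite, and we regard a building as its set of chambers with the gallery metric. When $W$ is affine, the building is \emph{Euclidean}; the examples include finite products of leafless trees and Bruhat--Tits buildings. Most Coxeter groups are neither finite nor affine, and Kac--Moody groups supply many thick buildings of these other types.

The simplest building of type $(W,S)$ is $W$ itself. Dranishnikov and Januszkiewicz \cite{DJ} embedded it isometrically in a finite product of trees, and Niblo and Reeves \cite{NR03} made it act properly on a CAT(0) cube complex. Caprace and M\"uhlherr \cite{CM} proved that this action is cocompact exactly when $(W,S)$ is \emph{affine-free}, meaning that its diagram has no irreducible affine subdiagram with at least three vertices. Recently, Cashen, Chu, and Tao \cite{CCT} showed that every finitely generated Coxeter group is quasi-isometric to a CAT(0) cube complex.

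The problem we consider is to find the analogue of the Dranishnikov--Januszkiewicz embedding for a thick building. The constructions of \cite{DJ,NR03} use the walls of $W$, and a wall of an apartment does not in general extend to a convex bipartition of the building. Right-angled buildings are an exception, since their Davis realizations \cite{Davis} are already cubical. Gromov hyperbolic buildings of bounded valence embed in finite products of trees by \cite{BoS,BDS}. On the other hand, Haettel \cite{Haettel} answered a question of Haglund by proving that a thick irreducible affine building of dimension at least $2$ is not quasi-isometric to a finite-dimensional CAT(0) cube complex. For general types, Dymara and Schick \cite{DS} proved that buildings have finite asymptotic dimension, but to our knowledge no embedding theorem of this kind is known. We show that the affine residues are the only factors that one needs in addition to trees.

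\begin{mainthm}\label{thm:main}
Let $X$ be a building of type $(W,S)$, and suppose that a group $G$ of type-preserving automorphisms of $X$ has finitely many orbits on chambers. Let $R_1,\dots,R_k$ represent the $G$-orbits of irreducible affine residues of rank at least $3$. Then $X$ embeds quasi-isometrically in
\[
T_1\times\cdots\times T_m\times(R_1\times\cdots\times R_k)^m,
\]
where $T_1,\dots,T_m$ are trees and $m$ depends only on $(W,S)$. In particular, $X$ embeds quasi-isometrically in a Euclidean building.
\end{mainthm}

We assume neither thickness nor local finiteness, and the trees may have infinite valence. The theorem applies to every group that acts geometrically on a building. It also yields embeddings of Kac--Moody groups over finite fields (Corollary~\ref{cor:KM}), many of which are simple and have no nontrivial linear representation \cite{CR09}.

Here is the idea of the proof. Fix a chamber $o$, and fold $X$ onto $W$ from $o$. The preimage of a half-space of $W$ breaks into connected pieces that we call \emph{branches}, and the branches organize themselves into finitely many trees. Pieces of preimages under the folding map were used in \cite{DS}, with bounded sets in place of half-spaces. To see how much distance the trees lose, we study the roots that dominate no simple root. An argument with limit roots shows that almost all of them lie in affine subsystems. It follows that, for each pair of chambers, all but a bounded part of the loss occurs in boundedly many affine residues. We recover that part by unfolding the affine residues, one after another along each tree, onto a single model. The outcome is similar in spirit to the embeddings of relatively hyperbolic groups due to Mackay and Sisto \cite{MS}, although $X$ need not be relatively hyperbolic.

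For affine-free types, the same construction is accurate up to an additive constant. A map of metric spaces is a \emph{$C$-rough isometry} if it changes each distance by at most $C$ and its image is $C$-dense. We identify a cube complex with its set of vertices under the edge-path metric.

\begin{mainthm}\label{thm:main2}
If $(W,S)$ is affine-free, then there is a constant $C$ such that every building of type $(W,S)$ admits a $C$-rough isometry to a CAT(0) cube complex that embeds isometrically in a product of $m$ trees. If $(W,S)$ is not affine-free, then no building of type $(W,S)$ is roughly isometric to a CAT(0) cube complex.
\end{mainthm}

Sections~\ref{sec:roots} and~\ref{sec:buildings} collect background on root systems and buildings. Section~\ref{sec:flats} contains the limit root argument and the facts about affine subsystems that we need. Section~\ref{sec:branches} introduces branches and constructs the trees, and Section~\ref{sec:miss} determines what the trees fail to measure. We prove Theorem~\ref{thm:main} in Section~\ref{sec:unfold} and Theorem~\ref{thm:main2} in Section~\ref{sec:cube}.

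\section{Roots and Dominance}\label{sec:roots}

General references for this section are \cite{BB,Humphreys}. Throughout the article, a quantity is called \emph{bounded} if it is at most a constant that depends only on $(W,S)$.

Let $V$ be the real vector space with basis $\{\alpha_s:s\in S\}$ and bilinear form $\ip{\alpha_s}{\alpha_t}=-\cos(\pi/m_{st})$. Let $\Phi=\Phi^+\sqcup\Phi^-$ be the root system of $W$ in $V$, and let $r_\alpha$ be the reflection in a root $\alpha$. The \emph{support} of a vector $\sum c_s\alpha_s$ is $\{s:c_s\neq0\}$, and its \emph{height} is $\sum c_s$. For $J\subseteq S$, the roots supported in $J$ form the root system $\Phi_J$ of the parabolic subgroup $W_J$.

The \emph{inversion set} of $w\in W$ is $N(w)=\{\alpha\in\Phi^+:w^{-1}\alpha\in\Phi^-\}$. The \emph{weak order} is given by $u\leq w$ if $N(u)\subseteq N(w)$, and in this case $N(w)=N(u)\sqcup uN(u^{-1}w)$. The word distance between any two elements $u,w$ is $|N(u)\mathbin{\triangle}N(w)|$. Each $\alpha\in\Phi$ determines a \emph{half-space}
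\[
H_\alpha=\{w\in W:w^{-1}\alpha\in\Phi^-\}.
\]
Its complement is $H_{-\alpha}$, and $wH_\alpha=H_{w\alpha}$.

\begin{definition}[Dominance and Crossing]
Let $\alpha,\beta\in\Phi^+$. We say that $\alpha$ \emph{dominates} $\beta$, and write $\beta\preceq\alpha$, if $H_\alpha\subseteq H_\beta$. Let $D(\alpha)=\{\beta\in\Phi^+:\beta\preceq\alpha\}$. We say that $\alpha$ and $\beta$ \emph{cross} if all four sets $H_{\pm\alpha}\cap H_{\pm\beta}$ are nonempty.
\end{definition}

\begin{proposition}[{\cite{BH}; see also \cite[Chapter~4]{BB}}]\label{prop:three}
Let $\alpha,\beta$ be distinct positive roots.
\begin{enumerate}
\item If $|\ip\alpha\beta|<1$, then $\alpha$ and $\beta$ cross, and $r_\alpha r_\beta$ has finite order.
\item If $\ip\alpha\beta\geq1$, then one of $\alpha,\beta$ dominates the other.
\item If $\ip\alpha\beta\leq-1$, then $H_\alpha\cap H_\beta=\varnothing$.
\end{enumerate}
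\end{proposition}

The three conclusions exclude one another, so the converses hold as well.

\begin{definition}[Ideals]
An \emph{ideal} is a finite set $Q\subseteq\Phi^+$ such that $D(\alpha)\subseteq Q$ and $H_\alpha\cap H_\beta\neq\varnothing$ for all $\alpha,\beta\in Q$.
\end{definition}

For example, $N(w)$ and $D(\alpha)$ are ideals. The following coloring is the device behind the embedding in \cite{DJ}. We fix one such coloring from now on.

\begin{lemma}\label{lem:color}
The positive roots can be colored with finitely many colors $1,\dots,m$ so that, in any ideal, the roots of each color form a chain under $\preceq$. In particular, an antichain in an ideal has at most $m$ elements.
\end{lemma}

\begin{proof}
By Selberg's lemma, $W$ has a torsion-free normal subgroup $\Gamma$ of finite index. Color $\alpha$ by the coset $r_\alpha\Gamma$. If distinct roots $\alpha,\beta$ have the same color, then $r_\alpha r_\beta$ is a nontrivial element of $\Gamma$, so it has infinite order. If they also lie in a common ideal, then only case (2) of Proposition~\ref{prop:three} is possible.
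\end{proof}

A nonempty connected subset $J\subseteq S$ is affine if and only if there is a vector $\delta_J$ with support $J$ and nonnegative coefficients that is orthogonal to $\alpha_s$ for every $s\in J$. In this case, $\delta_J$ is unique up to scaling, and every proper subset of $J$ generates a finite group. Moreover, $\Phi_J$ is a finite union of progressions $\beta+\ZZ a\delta_J$ with $a>0$, and for $\alpha,\beta\in\Phi_J^+$ we have $\beta\preceq\alpha$ if and only if $\alpha-\beta\in\RR_{\geq0}\delta_J$. Let $J^\perp$ be the set of elements of $S\setminus J$ that commute with all of $J$, and put $\wh J=J\cup J^\perp$.

\begin{lemma}\label{lem:gap}
There is a constant $\kappa>0$ with the following property. If $J$ is irreducible affine and $\gamma\in\Phi^+$, then either $\gamma\in\Phi_J\cup\Phi_{J^\perp}$ and $\ip\gamma{\delta_J}=0$, or else $\ip\gamma{\delta_J}\leq-\kappa$.
\end{lemma}

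\begin{proof}
A positive root has connected support, and its nonzero coefficients are at least $1$ \cite{Brink}. The number $\ip{\alpha_s}{\delta_J}$ is zero for $s\in\wh J$ and negative for $s\notin\wh J$. The lemma follows by expanding $\gamma$ in simple roots.
\end{proof}

Let $\cA$ be the collection of irreducible affine subsets $J\subseteq S$ with $|J|\geq3$. Thus, $(W,S)$ is affine-free when $\cA=\varnothing$.

\section{Buildings and Prefixes}\label{sec:buildings}

The facts about buildings recalled here can be found in \cite[Chapters~3--5]{AB}. Let $X$ be a building of type $(W,S)$ with Weyl distance $\omega\colon X\times X\to W$ and gallery metric $d$. Fix a chamber $o$, and define the \emph{folding map} $\rho\colon X\to W$ by $\rho(x)=\omega(o,x)$. It restricts to an isomorphism on each apartment containing $o$.

\begin{definition}[Prefixes]
For $u\leq\rho(x)$, the \emph{prefix} $x|_u$ is the unique chamber in $\rho^{-1}(u)$ that lies on a minimal gallery from $o$ to $x$. We write $x'\lessdot x$ if $x'$ is a prefix of $x$ and $d(x',x)=1$.
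\end{definition}

A prefix of a prefix of $x$ is a prefix of $x$. If $d(x,x')=1$, then either $x\lessdot x'$, or $x'\lessdot x$, or else $\rho(x)=\rho(x')$ and there is a chamber $p$ with $p\lessdot x$ and $p\lessdot x'$.

Each residue $R$ is convex and has a $1$-Lipschitz projection $\proj_R\colon X\to R$. The projection to a smaller residue inside $R$ factors through $\proj_R$. If $R$ has type $J$, and if $c\in R$ and $v=\omega(c,x)$, then
\begin{equation}\label{eq:gate}
N\bigl(\omega(c,\proj_Rx)\bigr)=N(v)\cap\Phi_J
\qquad\text{and}\qquad
d(\proj_Rx,x)=|N(v)\setminus\Phi_J|.
\end{equation}
If $J$ is a disjoint union of pairwise commuting sets $J_i$, then $R$ is a product of buildings of the types $J_i$. The metric on $R$ is the sum of the metrics on the factors, and the projection from $R$ to any of its $J_i$-residues reads off the $i$th coordinate.

For chambers $x,y$, let $P(x,y)$ be the set of all $u\in W$ such that $u\leq\rho(x)$, $u\leq\rho(y)$, and $x|_u=y|_u$. This set contains $1$ and is closed downward in weak order. It need not have a greatest element, but it has the following weaker property.

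\begin{lemma}\label{lem:convex}
If $N(v)\subseteq\bigcup_{u\in P(x,y)}N(u)$, then $v\in P(x,y)$.
\end{lemma}

\begin{proof}
Choose apartments $A\supseteq\{o,x\}$ and $A'\supseteq\{o,y\}$. The set $\rho(A\cap A')$ is convex in $W$, so it is an intersection of half-spaces. It contains $P(x,y)$, so each of these half-spaces has the form $H_{-\gamma}$ with $\gamma\in\Phi^+\setminus\bigcup_{u\in P(x,y)}N(u)$. Hence $v\in\rho(A\cap A')$. We have $v\leq\rho(x)$ and $v\leq\rho(y)$, and the chamber of $A\cap A'$ over $v$ equals both $x|_v$ and $y|_v$.
\end{proof}

We will use one result of Dymara and Schick.

\begin{lemma}[{\cite[Lemma~1]{DS}}]\label{lem:DS}
For every $K>0$, there is an $M>0$ such that each gallery-connected set $Z\subseteq X$ with $\operatorname{diam}\rho(Z)\leq K$ has diameter at most $M$.
\end{lemma}

\section{Free Roots and Flats}\label{sec:flats}

This section takes place entirely in the Coxeter group. Call a positive root \emph{free} if it dominates no simple root. The next proposition is a relative of the theorem of Caprace and M\"uhlherr \cite{CM}. We prove it with the limit roots of Hohlweg, Labb\'e, and Ripoll \cite{HLR}.

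\begin{proposition}\label{prop:free}
The set $\Omega$ of free roots that lie outside $\bigcup_{J\in\cA}\Phi_J$ is finite.
\end{proposition}

\begin{proof}
Suppose not, and let $\beta=\sum c_s\alpha_s$ run through a sequence of distinct elements of $\Omega$. Let $h$ be the height of $\beta$. After passing to a subsequence, we may assume that $\beta/h$ converges to a vector $\xi$ of height $1$ with nonnegative coefficients. By \cite[Theorem~2.7]{HLR}, we have $h\to\infty$ and $\ip\xi\xi=0$.

Put $p_s=\ip\beta{\alpha_s}$. Since $\beta$ is free and $D(\alpha_s)=\{\alpha_s\}$, Proposition~\ref{prop:three} gives $p_s<1$ for all $s$. Hence $\ip\xi{\alpha_s}\leq0$ for all $s$. As $\ip\xi\xi=0$, equality holds for every $s$ in the support $U$ of $\xi$. Therefore each connected component $J$ of $U$ is affine, and the part of $\xi$ supported on $J$ is $\lambda\delta_J$ for some $\lambda>0$.

Fix such a component, and write $\delta_J=\sum_{s\in J}e_s\alpha_s$. We have $\beta\notin\Phi_J$. This holds by the definition of $\Omega$ if $|J|\geq3$, and if $|J|=2$ it holds because every root in $\Phi_J^+$ dominates a simple root. Eventually the support of $\beta$ contains $J$, so Lemma~\ref{lem:gap} gives
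\[
r:=-\ip\beta{\delta_J}=-\sum_{s\in J}e_sp_s\geq\kappa.
\]
Together with the inequalities $p_s<1$, this shows that $|p_s|=O(r)$ for $s\in J$. Since $c_s=\lambda he_s+o(h)$ for $s\in J$, we eventually have
\[
\sum_{s\in J}c_sp_s=-\lambda hr+o(hr)\leq-\lambda\kappa h/2.
\]
On the other hand, $\sum_{s\notin U}c_sp_s\leq\sum_{s\notin U}c_s=o(h)$. Adding these estimates over the components of $U$ and over $S\setminus U$, we find that $1=\ip\beta\beta=\sum_sc_sp_s$ tends to $-\infty$. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:ideal}
Let $Q$ be an ideal, and let $u$ be maximal in weak order subject to $N(u)\subseteq Q$. Then
\[
Q\setminus N(u)\subseteq u\Omega\cup\bigcup_{J\in\cA}u\Phi_J.
\]
\end{corollary}

\begin{proof}
Let $\alpha\in Q\setminus N(u)$. We must show that the positive root $u^{-1}\alpha$ is free. If it dominates $\alpha_s$, then $H_\alpha\subseteq H_{u\alpha_s}$. If $u\alpha_s$ is positive, then it belongs to $Q$, and $N(us)=N(u)\sqcup\{u\alpha_s\}$ contradicts the maximality of $u$. If $u\alpha_s$ is negative, then $\gamma=-u\alpha_s$ belongs to $N(u)\subseteq Q$, and $H_\alpha\cap H_\gamma=\varnothing$. This is impossible in an ideal.
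\end{proof}

\begin{definition}[Flats]
A \emph{flat} is a pair $F=(w,J)$ such that $J\in\cA$ and $w$ is the shortest element of $wW_{\wh J}$. We write
\[
w_F=w,\qquad \delta_F=w\delta_J,\qquad \Phi_F=w\Phi_J^+\subseteq\Phi^+.
\]
We say that $F$ \emph{passes through} each element of $wW_{\wh J}$.
\end{definition}

For each $u\in W$ and $J\in\cA$, exactly one flat $F$ of type $J$ passes through $u$. It satisfies $w_F\leq u$ and $\Phi_F=u\Phi_J\cap\Phi^+$.

\begin{lemma}\label{lem:flat}
There is a constant $K$ such that the following hold for every flat $F=(w,J)$.
\begin{enumerate}
\item We have $N(w)=\{\gamma\in\Phi^+:\ip\gamma{\delta_F}>0\}$. In particular, the ray $\RR_{>0}\delta_F$ determines $F$.
\item If $\ip{u\alpha_s}{\delta_F}\leq0$ for all $s\in S$, then $F$ passes through $u$.
\item For each $\beta\in\Phi_F$, some $v\in H_\beta$ satisfies $N(w)\subseteq N(v)\subseteq N(w)\sqcup\Phi_F$. In particular, $D(\beta)\subseteq N(w)\sqcup\Phi_F$.
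\item A positive root $\gamma$ with $\ip\gamma{\delta_F}\neq0$ crosses at most $K$ roots of $\Phi_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\gamma\in N(w)$, then $w^{-1}\gamma$ is negative, and it lies outside $\Phi_{\wh J}$ because $w$ is shortest in its coset. If $\gamma\in\Phi^+\setminus N(w)$, then $w^{-1}\gamma$ is positive. Thus (1) follows from Lemma~\ref{lem:gap}. For (2), let $w'$ be the shortest element of $u^{-1}wW_{\wh J}$. Since $W_{\wh J}$ fixes $\delta_J$, we have $w'\delta_J=u^{-1}\delta_F$, and (1) gives $N(w')=\varnothing$. For (3), take $v=wr_{w^{-1}\beta}$. For (4), Lemma~\ref{lem:gap} gives $|\ip\gamma{\delta_F}|\geq\kappa$. Hence each of the finitely many progressions that make up $w\Phi_J$ contains boundedly many roots $\beta$ with $|\ip\gamma\beta|<1$.
\end{proof}

A root may belong to $\Phi_F$ for infinitely many flats $F$. The next definition selects at most one of them.

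\begin{definition}[Deep Roots]
A root $\alpha\in\Phi_F$ is \emph{deep in $F$} if there is a root $\beta\in\Phi_F$ with $\beta\prec\alpha$ and $N(w_F)\subseteq D(\beta)$.
\end{definition}

\begin{lemma}\label{lem:deep}
Deep roots have the following properties.
\begin{enumerate}
\item There is a constant $K_1$ such that, for every flat $F$, at most $K_1$ roots of $\Phi_F$ are not deep in $F$.
\item A root is deep in at most one flat.
\item If $\alpha$ is deep in $F$ and $\alpha\preceq\gamma\preceq\alpha'$ with $\alpha'\in\Phi_F$, then $\gamma$ is deep in $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\beta\in\Phi_F$, and suppose that some $\gamma\in N(w_F)$ is not dominated by $\beta$. Then every $\beta'\in D(\beta)\cap\Phi_F$ crosses $\gamma$. Indeed, the four required elements are $1$, $w_F$, an element of $H_\beta\setminus H_\gamma$, and the element $v$ of Lemma~\ref{lem:flat}(3). By Lemma~\ref{lem:flat}(1) and (4), we conclude that $N(w_F)\subseteq D(\beta)$ whenever $|D(\beta)\cap\Phi_F|>K$. In each progression of $w_F\Phi_J$, it follows that all positive roots after the first $K+1$ are deep.

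(2) Suppose that $\alpha$ is deep in $F_1$ and in $F_2$, with witnesses $\beta_1$ and $\beta_2$. If some $\beta_i$ lies in $\Phi_{F_1}\cap\Phi_{F_2}$, then $\alpha-\beta_i$ is a positive multiple of both $\delta_{F_1}$ and $\delta_{F_2}$, so $F_1=F_2$. Otherwise, Lemma~\ref{lem:flat}(3) gives $\beta_2\in N(w_{F_1})\subseteq D(\beta_1)$ and $\beta_1\in N(w_{F_2})\subseteq D(\beta_2)$. Then $\beta_1=\beta_2$, and we are in the first case after all.

(3) We have $\gamma\in D(\alpha')\subseteq N(w_F)\sqcup\Phi_F$. Since $w_F\notin H_\alpha$ and $H_\gamma\subseteq H_\alpha$, we have $\gamma\notin N(w_F)$. Thus $\gamma\in\Phi_F$, and a witness for $\alpha$ is also a witness for $\gamma$.
\end{proof}

\section{Branches and Trees}\label{sec:branches}

We return to the building $X$ and construct the trees in the two main theorems.

\begin{definition}[Branches]
For $\alpha\in\Phi^+$, form the graph with vertex set $\rho^{-1}(H_\alpha)$ whose edges are the pairs $x'\lessdot x$. A \emph{branch over $\alpha$} is a connected component of this graph, labeled by $\alpha$. Its \emph{color} is the color of $\alpha$. Let $B(x)$ be the set of branches that contain $x$.
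\end{definition}

The set $B(x)$ has one branch over each root of $N(\rho(x))$. If $x'\lessdot x$, then $B(x)$ is obtained from $B(x')$ by adding one branch. If $\beta\preceq\alpha$, then each branch over $\alpha$ is contained in a unique branch over $\beta$. Hence the set
\[
I(x,y)=\{\alpha\in\Phi^+:\text{some branch over $\alpha$ contains both $x$ and $y$}\}
\]
is an ideal. It contains $N(u)$ for every $u\in P(x,y)$. The following partial converse is the analogue of \cite[Lemma~3]{DS} for half-spaces.

\begin{lemma}\label{lem:constant}
If $N(u)\subseteq D(\alpha)$, then the prefix $x|_u$ is defined and constant on each branch over $\alpha$. In particular, if also $\alpha\in I(x,y)$, then $u\in P(x,y)$.
\end{lemma}

\begin{proof}
The hypothesis says that $u$ lies below every element of $H_\alpha$. If $x'\lessdot x$ is an edge of the branch, then $x'|_u$ is a prefix of $x$, so it equals $x|_u$.
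\end{proof}

For each color $i$, define a rooted tree $T_i$ as follows. Its base vertex is $X$, and its other vertices are the branches of color $i$. Let $b$ be such a branch, lying over $\alpha$. If $D(\alpha)\setminus\{\alpha\}$ has no root of color $i$, then the parent of $b$ is $X$. Otherwise, let $\beta$ be the greatest such root; the parent of $b$ is the branch over $\beta$ that contains $b$.

By Lemma~\ref{lem:color}, the branches of color $i$ in $B(x)$ form a path in $T_i$ issuing from $X$. Let $\tau_i(x)$ be the last vertex of this path, and put
\begin{equation}\label{eq:dT}
\begin{split}
d_T(x,y)&=\sum_{i=1}^m d_{T_i}(\tau_i(x),\tau_i(y))=|B(x)\mathbin{\triangle}B(y)|\\
&=|N(\rho(x))\setminus I(x,y)|+|N(\rho(y))\setminus I(x,y)|.
\end{split}
\end{equation}

\begin{proposition}\label{prop:upper}
For all $x,y\in X$, we have $d_T(x,y)\leq d(x,y)+m$.
\end{proposition}

\begin{proof}
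Choose a minimal gallery from $x$ to $y$. Assign to each branch in $B(x)\mathbin{\triangle}B(y)$ one step at which the gallery enters or leaves that branch. A step from $z$ to $z'$ receives at most one branch unless there is a chamber $p$ with $p\lessdot z$ and $p\lessdot z'$. In that case, $B(z)=B(p)\cup\{b\}$ and $B(z')=B(p)\cup\{b'\}$ for branches $b,b'$ over the same root $\alpha$, and the step receives at most these two.

Suppose that it receives two. Then one of $b,b'$ contains $x$ and the other contains $y$, so $\alpha\in N(\rho(x))\setminus I(x,y)$. No other step receives a branch over $\alpha$. If $\beta\prec\alpha$, then $\beta\in N(\rho(p))$, so $b\cup\{p\}\cup b'$ lies in a single branch over $\beta$. Thus $\beta\in I(x,y)$. This shows that $\alpha$ is minimal in $N(\rho(x))\setminus I(x,y)$. By Lemma~\ref{lem:color}, at most $m$ steps receive two branches.
\end{proof}

\section{What Do the Trees Miss?}\label{sec:miss}

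The pseudometric $d_T$ can be much smaller than $d$ when two chambers share many branches but have no long common prefix. We now show that only affine subsystems can cause this.

\begin{proposition}\label{prop:excess}
Let $x,y\in X$, let $u$ be a maximal element of $P(x,y)$, and put $E=I(x,y)\setminus N(u)$. There is a set $U\subseteq S$, which is a disjoint union of pairwise commuting members of $\cA$, such that $|E\setminus u\Phi_U|$ is bounded.
\end{proposition}

\begin{proof}
Write $P=P(x,y)$ and $I=I(x,y)$, and let $Q$ be the ideal $\bigcup_{v\in P}N(v)$. By Lemma~\ref{lem:convex}, $u$ is maximal subject to $N(u)\subseteq Q$.

\smallskip
{\bf Step 1:} \emph{Apart from boundedly many roots, $E$ is covered by the sets $\Phi_F$ for boundedly many flats $F$ with $w_F\in P$.}

By Corollary~\ref{cor:ideal}, the set $Q\setminus N(u)$ is covered by $u\Omega$ and the sets $\Phi_F$ for the flats $F$ through $u$. The ideal $I$ is the union of the sets $D(\alpha)$ over its maximal elements $\alpha$, and there are at most $m$ of these. For each one, choose $v$ maximal subject to $N(v)\subseteq D(\alpha)$. Then $v\in P$ by Lemma~\ref{lem:constant}, so $N(v)\subseteq Q$. By Corollary~\ref{cor:ideal} again, $D(\alpha)\setminus Q$ is covered by $v\Omega$ and the sets $\Phi_F$ for the flats $F$ through $v$. Every flat through an element of $P$ has $w_F\in P$.

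\smallskip
{\bf Step 2:} \emph{If $w_F\in P$ and $F$ does not pass through $u$, then $|E\cap\Phi_F|\leq K$.}

By Lemma~\ref{lem:flat}(2), some $s\in S$ has $\ip{u\alpha_s}{\delta_F}>0$. If $u\alpha_s$ were positive, then it would lie in $N(w_F)\subseteq Q$ by Lemma~\ref{lem:flat}(1), and $us$ would contradict the maximality of $u$. Hence $\gamma=-u\alpha_s$ belongs to $N(u)$. Since $\ip\gamma{\delta_F}<0$, we have $\gamma\notin N(w_F)\sqcup\Phi_F$.

Now let $\beta\in E\cap\Phi_F$. We have $\rho(x)\in H_\beta\cap H_\gamma$, $u\in H_{-\beta}\cap H_\gamma$, and $1\in H_{-\beta}\cap H_{-\gamma}$. Lemma~\ref{lem:flat}(3) supplies an element of $H_\beta\cap H_{-\gamma}$. Thus $\beta$ crosses $\gamma$, and Lemma~\ref{lem:flat}(4) applies.

\smallskip
{\bf Step 3:} \emph{If $J,J'\in\cA$ are distinct and $J'\not\subseteq J^\perp$, then the smaller of $|E\cap u\Phi_J|$ and $|E\cap u\Phi_{J'}|$ is bounded.}

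Let $v=u^{-1}\rho(x)$, so that $u^{-1}E\subseteq N(v)$. Only finitely many roots of $\Phi_{J'}$ have support smaller than $J'$, so we may assume that some $\gamma\in N(v)$ has support $J'$. Since $J'$ is contained in neither $J$ nor $J^\perp$, Lemma~\ref{lem:gap} gives $\ip\gamma{\delta_J}\neq0$. By Proposition~\ref{prop:three}, each $\beta\in N(v)\cap\Phi_J$ either crosses $\gamma$ or is comparable to it. At most $K$ of them cross $\gamma$. Lemma~\ref{lem:flat}(3), applied to the flats $(1,J)$ and $(1,J')$, gives $D(\beta)\subseteq\Phi_J$ and $D(\gamma)\subseteq\Phi_{J'}$. Hence $\gamma\not\preceq\beta$, and $\beta\preceq\gamma$ forces $\beta$ to lie in the finite set $\Phi_{J\cap J'}$.

\smallskip
By Steps 1 and 2, all but boundedly many elements of $E$ lie in $\bigcup_{J\in\cA}u\Phi_J$. Take $U$ to be the union of those $J\in\cA$ for which $|E\cap u\Phi_J|$ exceeds the bound in Step 3.
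\end{proof}

Given a flat $F=(w,J)$ and a chamber $x$ with $w\leq\rho(x)$, let $\pi_F(x)$ be the projection of $x$ to the $J$-residue that contains $x|_w$. By \eqref{eq:gate},
\begin{equation}\label{eq:piF}
N(\rho(\pi_F(x)))=N(w)\sqcup\bigl(N(\rho(x))\cap\Phi_F\bigr)
\quad\text{and}\quad
d(x|_w,\pi_F(x))=|N(\rho(x))\cap\Phi_F|.
\end{equation}

\begin{corollary}\label{cor:distance}
There is a constant $C_0$ such that, for all $x,y\in X$, we have
\[
d(x,y)\leq d_T(x,y)+\sum_{F\in\cF}d(\pi_F(x),\pi_F(y))+C_0
\]
for some set $\cF$ of at most $|\cA|$ flats, each satisfying $w_F\in P(x,y)$.
\end{corollary}

\begin{proof}
Let $u$, $E$, and $U$ be as in Proposition~\ref{prop:excess}. Let $z=x|_u=y|_u$, and let $R$ be the $U$-residue containing $z$. By \eqref{eq:gate},
\[
d(x,\proj_Rx)=\bigl|\bigl(N(\rho(x))\setminus N(u)\bigr)\setminus u\Phi_U\bigr|\leq|N(\rho(x))\setminus I(x,y)|+|E\setminus u\Phi_U|.
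\]
The same estimate holds for $y$. By \eqref{eq:dT}, it follows that $d(x,y)\leq d_T(x,y)+d(\proj_Rx,\proj_Ry)+C_0$.

The distance $d(\proj_Rx,\proj_Ry)$ is the sum, over the components $J$ of $U$, of the distances between the projections of $x$ and $y$ to the $J$-residue of $z$. Let $F$ be the flat of type $J$ through $u$. Then $w_F\leq u$, and the chamber $x|_{w_F}=y|_{w_F}$ lies in the $\wh J$-residue of $z$. Because that residue is a product, the term corresponding to $J$ equals $d(\pi_F(x),\pi_F(y))$.
\end{proof}

\section{Unfolding the Affine Residues}\label{sec:unfold}

To prove Theorem~\ref{thm:main}, we must record the infinitely many projections $\pi_F$ with finitely many Lipschitz maps. This is possible because $\pi_F$ becomes almost constant as soon as a path in $T_i$ leaves the deep roots of $F$.

\begin{lemma}\label{lem:exit}
There is a constant $M$ with the following property. Suppose that $\alpha$ is deep in a flat $F$, that $\alpha\prec\alpha'$, and that $\alpha'\notin\Phi_F$. Then $\pi_F(b')$ has diameter at most $M$ for every branch $b'$ over $\alpha'$.
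\end{lemma}

\begin{proof}
Let $F=(w,J)$. Since $N(w)\subseteq D(\alpha')$, Lemma~\ref{lem:constant} shows that $\pi_F$ is the projection to a single residue on all of $b'$. Hence $\pi_F(b')$ is gallery-connected.

The root $\alpha'$ is not in $w\Phi_J$. It is not in $w\Phi_{J^\perp}$ either, since it is not orthogonal to $\alpha$. Thus $\ip{\alpha'}{\delta_F}\neq0$. Also $\alpha'\notin N(w)$, since $w\notin H_\alpha$. By Lemma~\ref{lem:flat}(3), for each $\beta\in\Phi_F$ the half-space $H_{-\alpha'}$ meets both $H_\beta$ and $H_{-\beta}$. If $\beta$ lies in exactly one of $N(\rho(x))$ and $N(\rho(x'))$ for some $x,x'\in b'$, then $\beta$ therefore crosses $\alpha'$. By Lemma~\ref{lem:flat}(4) and \eqref{eq:piF}, the set $\rho(\pi_F(b'))$ has diameter at most $K$. Now apply Lemma~\ref{lem:DS}.
\end{proof}

For the rest of this section, let $G$ and $R_1,\dots,R_k$ be as in Theorem~\ref{thm:main}. An irreducible affine residue $R$ has a piecewise Euclidean CAT(0) realization $|R|$, whose metric we denote by $d_E$. We identify chambers with their barycenters and scale the metric so that $d_E\leq d$ on chambers. There is a constant $A$ such that $d\leq Ad_E+A$ on the chambers of every such residue.

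An element of $G$ that carries one chamber of $R_j$ to another stabilizes $R_j$. Hence the stabilizer of $R_j$ has finitely many orbits on its chambers. After enlarging $A$, we may assume that each of these orbits is $A$-dense in $|R_j|$ for every $j$.

Fix a color $i$ and an index $j$. Suppose that $b$ is a branch of color $i$ over a root $\alpha$ that is deep in a flat $F=(w,J)$. This flat is unique by Lemma~\ref{lem:deep}(2). Let $c_b$ be the common value of $x|_w$ for $x\in b$, and let $R_b$ be the $J$-residue containing $c_b$. Let $\nu(b)$ be the number of roots of color $i$ in $D(\alpha)$ that are deep in $F$. Let
\[
\sigma_b\colon|R_b|\to|R_b|
\]
be the nearest-point projection to the closed ball of radius $4m\nu(b)$ about $c_b$. This map is radial and $1$-Lipschitz. We call such a branch $b$ \emph{active} if $R_b$ is in the $G$-orbit of $R_j$. All other vertices of $T_i$ are \emph{inactive}.

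\begin{lemma}\label{lem:maps}
Let $L=M+A+4m$. There are maps $f_b\colon b\to|R_j|$, one for each vertex $b$ of $T_i$, with the following properties.
\begin{enumerate}
\item If $b$ is inactive, then $f_b$ is constant.
\item If $b$ is active, then $f_b=g_b\circ\sigma_b\circ\proj_{R_b}$ for some $g_b\in G$ with $g_bR_b=R_j$.
\item If $b'$ is a child of $b$, then $d_E(f_b(x),f_{b'}(x))\leq L$ for all $x\in b'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_X$ be any constant map. Suppose that $f_b$ has been defined and that $b'$ is a child of $b$.

{\bf Case 1:} The branch $b$ is active, and the roots under $b$ and $b'$ are deep in the same flat. Then $c_{b'}=c_b$, $R_{b'}=R_b$, and $\nu(b')=\nu(b)+1$. Put $g_{b'}=g_b$. The two radii differ by $4m$, so (3) holds.

{\bf Case 2:} Otherwise, the set $f_b(b')$ has diameter at most $M$. This is clear if $b$ is inactive. If $b$ is active with flat $F$, then the root under $b'$ is not in $\Phi_F$, by Lemma~\ref{lem:deep}(3), and we apply Lemma~\ref{lem:exit}. Choose a point $p\in f_b(b')$.

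If $b'$ is inactive, let $f_{b'}$ be constant with value $p$. If $b'$ is active with flat $F'$, choose $g_{b'}$ so that $d_E(g_{b'}c_{b'},p)\leq A$. The parent $b$ does not lie over a root that is deep in $F'$, since we would then be in Case 1. By Lemma~\ref{lem:deep}(3), it follows that $\nu(b')=1$. Thus $f_{b'}$ takes its values within distance $A+4m$ of $p$. In both situations, (3) holds.
\end{proof}

Define $f_{ij}\colon X\to|R_j|$ by $f_{ij}(x)=f_{\tau_i(x)}(x)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that the maps $\tau_i$ and $f_{ij}$ together form a quasi-isometric embedding. The upper bound for the maps $\tau_i$ is Proposition~\ref{prop:upper}. If $x'\lessdot x$, then both chambers lie in $\tau_i(x')$, and $\tau_i(x)$ is either $\tau_i(x')$ or one of its children. Each $f_b$ is $1$-Lipschitz, so $d_E(f_{ij}(x'),f_{ij}(x))\leq1+L$. Hence $f_{ij}$ is $2(1+L)$-Lipschitz.

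For the lower bound, fix $x,y\in X$ and write $t=d_T(x,y)$. Let $F$ be a flat with $w_F\in P(x,y)$. By Corollary~\ref{cor:distance}, it suffices to bound $d(\pi_F(x),\pi_F(y))$ by a fixed affine function of $t$ and $\max_{i,j}d_E(f_{ij}(x),f_{ij}(y))$. Let $c=x|_{w_F}=y|_{w_F}$ and $n=|I(x,y)\cap\Phi_F|$. By \eqref{eq:dT} and \eqref{eq:piF}, both $\pi_F(x)$ and $\pi_F(y)$ are within distance $n+t$ of $c$. If $n\leq\max\{t,2K_1\}$, this gives $d(\pi_F(x),\pi_F(y))\leq4t+4K_1$.

Suppose instead that $n>\max\{t,2K_1\}$. By Lemma~\ref{lem:deep}(1), there is a color $i$ such that at least $n/(2m)$ roots of color $i$ in $I(x,y)$ are deep in $F$. Let $\alpha$ be the greatest of all such roots, and let $b$ be the branch over $\alpha$ containing $x$ and $y$. Choose $j$ so that $b$ is active. We have $c_b=c$ and $4m\nu(b)\geq2n\geq n+t$, so $\sigma_b$ fixes $\pi_F(x)$ and $\pi_F(y)$. Therefore
\[
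d_E(f_b(x),f_b(y))=d_E(\pi_F(x),\pi_F(y)).
\]

If some child of $b$ contains both $x$ and $y$, then its root is not in $\Phi_F$, by Lemma~\ref{lem:deep}(3) and the choice of $\alpha$. In this case, Lemma~\ref{lem:exit} gives $d(\pi_F(x),\pi_F(y))\leq M$. Otherwise, $b$ lies on the geodesic from $\tau_i(x)$ to $\tau_i(y)$ in $T_i$, which has length at most $t$. Applying Lemma~\ref{lem:maps}(3) along this geodesic, we obtain
\[
d(\pi_F(x),\pi_F(y))\leq A\bigl(d_E(f_{ij}(x),f_{ij}(y))+Lt\bigr)+A.
\]
This proves the lower bound.

Finally, attaching rays turns each $T_i$ into a tree in which every vertex has valence at least $2$, which is a building of type $\widetilde A_1$. The target is then contained in a finite product of Euclidean buildings, and such a product is a Euclidean building.
\end{proof}

\begin{corollary}\label{cor:KM}
Every minimal split Kac--Moody group over a finite field, equipped with a word metric, embeds quasi-isometrically in a Euclidean building. If its Weyl group is affine-free, then it embeds quasi-isometrically in a finite product of trees.
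\end{corollary}

\begin{proof}
The group acts chamber-transitively on each half $X_\pm$ of its twin building. Caprace and R\'emy \cite{CR10} proved that its orbit maps into $X_+\times X_-$ are quasi-isometric embeddings. Apply Theorem~\ref{thm:main} to both factors.
\end{proof}

\section{The Cube Complex}\label{sec:cube}

It remains to prove Theorem~\ref{thm:main2}. The building $X$ is again arbitrary. We apply Sageev's construction \cite{Sageev} to the branches; for $X=W$, this gives the complex of \cite{NR03}.

\begin{definition}[The Graph $Y$]
A vertex of $Y$ is a finite set $Z$ of pairwise intersecting branches with the following property: if $b\in Z$ lies over $\alpha$ and $\beta\preceq\alpha$, then the branch over $\beta$ containing $b$ belongs to $Z$. Two vertices are adjacent if they differ by one branch.
\end{definition}

Each $B(x)$ is a vertex of $Y$. The branches in a vertex $Z$ correspond bijectively to the roots in an ideal, and we order them accordingly.

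\begin{lemma}\label{lem:Y}
The graph $Y$ is the $1$-skeleton of a CAT(0) cube complex. Its metric is $d_Y(Z,Z')=|Z\mathbin{\triangle}Z'|$, and it embeds isometrically in $T_1\times\cdots\times T_m$.
\end{lemma}

\begin{proof}
A maximal element of $Z\setminus Z'$ is maximal in $Z$, so deleting it leaves a vertex. Repeating this joins $Z$ to $Z\cap Z'$, and the formula for $d_Y$ follows. Given three vertices, the set $\mu(Z_1,Z_2,Z_3)$ of branches that lie in at least two of them is again a vertex, because any two of its elements lie in a common $Z_i$. Thus $Y$ is a median graph with median $\mu$. Median graphs are the $1$-skeleta of CAT(0) cube complexes \cite{Chepoi}. The branches of color $i$ in $Z$ form a path in $T_i$ issuing from $X$, and the endpoints of these $m$ paths give the embedding.
\end{proof}

Call a point $z$ a \emph{$C$-median} of $x_1,x_2,x_3$ if $d(x_a,z)+d(z,x_b)\leq d(x_a,x_b)+C$ whenever $a\neq b$. We will deduce the density of $B(X)$ in $Y$ from the existence of such points. Chatterji and Dru\c{t}u \cite{CD} prove an implication of the same kind for spaces with measured walls.

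\begin{proof}[Proof of Theorem~\ref{thm:main2}]
First suppose that $\cA=\varnothing$. Given $x,y\in X$, let $u$ and $E$ be as in Proposition~\ref{prop:excess}, and let $z=x|_u=y|_u$. Then $|E|$ is bounded. By \eqref{eq:dT} and Proposition~\ref{prop:upper},
\[
d(x,y)\leq d(x,z)+d(z,y)=d_T(x,y)+2|E|\leq d(x,y)+m+2|E|.
\]
Hence $B\colon X\to Y$ changes distances by a bounded amount. The display also shows that $z$ is a $C_1$-median of $o,x,y$, where $C_1$ depends only on $(W,S)$. Since $o$ was arbitrary, every triple of chambers has a $C_1$-median.

For vertices $Z,Z_1,Z_2,Z_3$ of $Y$, a count of branches gives
\[
2\,d_Y\bigl(Z,\mu(Z_1,Z_2,Z_3)\bigr)\leq\sum_{a<b}\bigl(d_Y(Z_a,Z)+d_Y(Z,Z_b)-d_Y(Z_a,Z_b)\bigr).
\]
Thus the median of three points of $B(X)$ is within a bounded distance $C_2$ of $B(X)$. Since $\mu$ is $1$-Lipschitz in each variable, the median of three vertices within distance $r$ of $B(X)$ is within distance $3r+C_2$ of $B(X)$.

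Now let $Z$ be any vertex of $Y$. It has at most $m$ maximal elements. We claim that each set $\Sigma$ of maximal elements is contained in a vertex $Z_\Sigma$ at bounded distance from $B(X)$. If $|\Sigma|\leq2$, take $Z_\Sigma=B(x)$ for a chamber $x$ that lies in every member of $\Sigma$. Otherwise, choose distinct $b_1,b_2,b_3\in\Sigma$, and by induction take the median of the three vertices $Z_{\Sigma\setminus\{b_a\}}$. The induction has at most $m$ stages, so the claim holds.

When $\Sigma$ consists of all the maximal elements, we have $Z\subseteq Z_\Sigma$. Hence there is a chamber $x$ for which $|Z\setminus B(x)|$ is bounded. The vertex $Z\cap B(x)$ lies over an ideal $Q\subseteq N(\rho(x))$. Corollary~\ref{cor:ideal} provides an element $v$ with $N(v)\subseteq Q$ and $|Q\setminus N(v)|\leq|\Omega|$. The vertex $B(x|_v)$ is the part of $B(x)$ over $N(v)$, so its distance from $Z$ is at most $|Z\setminus B(x)|+|\Omega|$. Together with Lemma~\ref{lem:Y}, this proves the first assertion.

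For the second, let $J\in\cA$, and suppose that $X$ is roughly isometric to a CAT(0) cube complex. Then every triple in $X$ has a $C$-median for some fixed $C$. The same holds in $W_J$, which is a $1$-Lipschitz retract of $X$. Realize $W_J$ as the set of alcoves cut out by the hyperplanes $\{\varphi=a\}$, where $a\in\ZZ$ and $\varphi$ ranges over the positive roots of an irreducible finite crystallographic root system of rank at least $2$. Alcoves containing points $p$ and $q$ are at distance $\sum_\varphi|\varphi(p)-\varphi(q)|+O(1)$. Consequently, the value of each $\varphi$ at a $C$-median is within $O(C+1)$ of the median of its three values.

Choose positive roots $\varphi_1,\varphi_2$ whose sum is a root, and choose three points at which $(\varphi_1,\varphi_2)$ takes the values $(0,0)$, $(n,0)$, and $(0,n)$. At a $C$-median of these points, $\varphi_1$ and $\varphi_2$ are $O(C+1)$, while $\varphi_1+\varphi_2=n+O(C+1)$. This is impossible for large $n$.
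\end{proof}

\begin{remark}
Let the diagram of $(W,S)$ be a path with at least seven vertices and with every edge labeled $6$. This system is affine-free, but it is neither right-angled nor Gromov hyperbolic. Over a large finite field, a complete Kac--Moody group of this type has property~(T) \cite{DyJ}, so it fixes a point whenever it acts on a finite-dimensional CAT(0) cube complex \cite{NR97}. It acts chamber-transitively on its building, which is unbounded. Thus the rough isometry in Theorem~\ref{thm:main2} cannot in general be made equivariant.
\end{remark}

\end{document}
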